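\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{mainteo}{Theorem}
\newtheorem{maincor}[mainteo]{Corollary}
\newtheorem{mainquest}[mainteo]{Question}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\zn}[1]{\lVert #1\rVert_{\Z}}
\newcommand{\lone}[1]{\lVert #1\rVert_{1}}
\newcommand{\rC}{\widetilde C}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\str}{str}

\title{On the speed of vanishing of simplicial volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

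\begin{document}

\begin{abstract}
We study the number of singular simplices needed to represent $d$ times the fundamental class of a closed $n$-manifold with zero simplicial volume. We prove that $(\log d)^{1+o(1)}$ simplices suffice if the manifold has an open cover of multiplicity at most $n$ by virtually solvable sets, or if it is rationally inessential. The exponent $1$ is optimal in every dimension $n\ge3$.

As applications, we show that functorial semi-norms of stretched exponential growth vanish on simply connected spaces, we sharpen Gromov's isolation theorem for collapsed manifolds, and we bound the systolic volume of multiples of homology classes of solvable groups.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{integral $\ell^1$-norm} of a class $\alpha\in H_n(X;\Z)$ counts the singular simplices that are needed to represent it:
\[
\zn{\alpha}=\min\Big\{\sum_i|a_i| \ \Big|\ \sum_i a_i\sigma_i \text{ is an integral cycle representing }\alpha\Big\}.
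\]
For an oriented closed connected $n$-manifold $M$, the sequence $\Sigma(M)=(\zn{d[M]})_{d\ge1}$ is called the \emph{secondary simplicial volume} of $M$. Its slope is Gromov's simplicial volume \cite{Gro82}:
\[
\lVert M\rVert=\lim_{d\to\infty}\frac{\zn{d[M]}}{d}.
\]
When $\lVert M\rVert=0$, L\"oh proposed to use the growth of $\Sigma(M)$ to measure how strongly the simplicial volume vanishes \cite{Loh16,Loh18}. The bottom of this scale is understood: $\Sigma(M)$ has a bounded subsequence if and only if some closed $n$-manifold maps to $M$ with arbitrarily large degree \cite[Corollary 5.5]{Loh16}. Fauser and L\"oh found manifolds with $\lVert M\rVert=0$ for which $\Sigma(M)$ tends to infinity \cite{FL19}. This leaves the problem of finding the rate of growth between ``bounded'' and ``sublinear''.

Most known manifolds with zero simplicial volume come from Gromov's vanishing theorem. Call an open set $U\subseteq M$ \emph{amenable} (respectively, \emph{virtually solvable}) if the image of $\pi_1(U,x)\to\pi_1(M,x)$ has this property for every $x\in U$. The theorem says that $\lVert M\rVert=0$ if $M$ is covered by amenable open sets with multiplicity at most $n$ \cite{Gro82}. It gives only $\zn{d[M]}=o(d)$, and we are not aware of a better estimate in the literature, even for general simply connected manifolds. Our main result shows that for virtually solvable covers the growth is almost logarithmic.

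\begin{mainteo}\label{thm-main}
Let $M$ be an oriented closed connected $n$-manifold, $n\ge1$. Suppose that
\begin{enumerate}
\item $M$ has a cover of multiplicity at most $n$ by virtually solvable open sets, or
\item $M$ is rationally inessential, that is, $[M]$ maps to zero in $H_n(\pi_1(M);\Q)$.
\end{enumerate}
Then for every $\eps>0$ there is a constant $K$ such that, for all $d\ge2$,
\[
\zn{d[M]}\le K(\log d)^{1+\eps}.
\]
\end{mainteo}

Condition (1) holds for simply connected manifolds, nilmanifolds and solvmanifolds, using the cover $\{M\}$. It also holds for every circle bundle over an $(n-1)$-manifold, using the preimages of the open stars of a fine nerve of the base. Circle bundles show that the exponent is optimal.

\begin{mainteo}\label{thm-lower}
Let $W$ be an oriented closed connected hyperbolic manifold of dimension $n-1\ge2$. Let $M\to W$ be an oriented circle bundle with nonzero real Euler class. Then there is $c>0$ such that, for all $d\ge2$,
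\[
\zn{d[M]}\ge c\log d .
\]
\end{mainteo}

Such bundles exist for every $n\ge3$, since there are closed hyperbolic manifolds with positive second Betti number in every dimension at least two \cite{MR81}. For them, and for the worst case in Theorem~\ref{thm-main}, the growth of $\Sigma(M)$ is therefore $(\log d)^{1+o(1)}$.

The proof of Theorem~\ref{thm-lower} uses an analogue of the Seifert volume of Brooks and Goldman \cite{BG84}. We claim no novelty for the qualitative consequence that degrees of maps from a fixed manifold to $M$ are bounded. For $n=3$ it is due to Brooks and Goldman. The general case was asked about in \cite{FL19}, and has been studied in work of Neofytidis, Sun, Tian, Wang and Wang on mapping degrees of circle bundles.

If the whole fundamental group is virtually solvable, the constant can be chosen independently of the space. Say that a group has \emph{type $\ell$} if it has a normal solvable subgroup whose derived length and index are both at most $\ell$. Subgroups of a group of type $\ell$ have type $\ell$.

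\begin{mainteo}\label{thm-uniform}
Fix $n,\ell\ge1$ and $\eps>0$. There is a constant $K$ with the following property. If $X$ is a path-connected space whose fundamental group has type $\ell$, then for all $\alpha\in H_n(X;\Z)$ and $d\ge2$,
\[
\zn{d\alpha}\le K(\log d)^{1+\eps}\zn{\alpha}.
\]
\end{mainteo}

The upper bounds have two ingredients. The first trades a large integer for a chain of doublings, each of bounded cost. This is the device by which Bertolotti and Frigerio \cite{BF24} and Bertolotti and Had\v ziosmanovi\'c \cite{BH25} fill cycles in tori with logarithmically many simplices; binary expansions play a similar role in \cite{KMS13}. In a torus, doubling is a self-map. In a Postnikov tower it is only available one layer at a time, and this leads to a bound $(\log d)^r$ with $r$ large. The second ingredient shortens the resulting chains by Toom's interpolation scheme for fast multiplication \cite{Too63}, and lowers the exponent from $r$ to $1+\eps$. Both steps take place in the Breen--Deligne resolution, whose bounded homotopies were also exploited by Clausen and Scholze \cite{Sch20}.

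\subsection*{Functorial semi-norms}
A \emph{functorial semi-norm} in degree $n$ is a choice of a semi-norm on $H_n(X;\R)$ for every space $X$, such that no continuous map increases it. Gromov asked whether functorial semi-norms vanish on simply connected spaces \cite[5.35]{Gro99}. Crowley and L\"oh showed that the answer is negative if infinite values are allowed. They obtained a positive answer for finite semi-norms in degrees at most six, and for those that are multiplicative under finite covers \cite{CL15}. We obtain a positive answer in all degrees under a weak growth condition.

\begin{maincor}\label{cor-seminorm}
Let $|\cdot|$ be a functorial semi-norm in degree $n\ge1$. Suppose that there are $C>0$ and $0<a<1$ such that $|\beta|\le C\exp(\zn{\beta}^{\,a})$ for all integral classes $\beta$ of all spaces. Then $|\cdot|$ vanishes on every path-connected space with virtually solvable fundamental group, and on the fundamental class of every manifold as in Theorem~\ref{thm-main}.

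In contrast, for every $n\ge3$ there is a functorial semi-norm with $|\beta|\le\exp(C\zn\beta)$ that is nonzero on the fundamental class of such a manifold.
\end{maincor}

\begin{proof}
Let $\alpha$ be an integral class covered by Theorem~\ref{thm-main} or~\ref{thm-uniform}, and choose $\eps$ with $a(1+\eps)<1$. Then $d|\alpha|\le C\exp(\zn{d\alpha}^{\,a})=d^{o(1)}$, so $|\alpha|=0$. Integral classes span real homology, and the first statement follows.

For the second, take $M$ as in Theorem~\ref{thm-lower}. Following \cite{CL15}, let $|\beta|$ be the supremum of all $|d|$ such that $f_*\beta=d[M]$ for some map $f\colon X\to M$. This is a functorial semi-norm with $|[M]|\ge1$, and Theorem~\ref{thm-lower} gives $|\beta|\le\exp(\zn\beta/c)$ for integral $\beta$.
\end{proof}

\subsection*{Collapsed manifolds}
Gromov's isolation theorem says that a manifold that is sufficiently collapsed under a lower Ricci curvature bound has zero simplicial volume \cite{Gro82}. Theorem~\ref{thm-main} adds a rate.

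\begin{maincor}
For every $n$ there is $v_n>0$ with the following property. Let $M$ be an oriented closed connected Riemannian $n$-manifold with $\mathrm{Ric}>-(n-1)$, all of whose unit balls have volume at most $v_n$. Then $\zn{d[M]}\le(\log d)^{1+o(1)}$. In particular, this holds for manifolds with zero minimal volume.
\end{maincor}

\begin{proof}
By the generalized Margulis lemma \cite[Theorem 1]{KW11}, there is $\delta=\delta(n)\in(0,1)$ such that the fundamental group of every $\delta$-ball has virtually nilpotent image in $\pi_1(M)$. Guth \cite{Gut17} proved that there is $c_n>0$ such that, if all $R$-balls have volume at most $c_nR^n$, then the Uryson $(n-1)$-width is at most $R$. In that case $M$ has an open cover of multiplicity at most $n$ by sets of diameter less than $2R$. Take $R=\delta/2$ and $v_n=c_nR^n$, and apply Theorem~\ref{thm-main}.
\end{proof}

\subsection*{Systolic volume of multiples}
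Let $G$ be a finitely presented group and $\alpha\in H_n(G;\Z)$. Consider oriented polyhedral pseudomanifolds mapping to $K(G,1)$ and representing $\alpha$, in which all loops that are nontrivial in $G$ have length at least $1$. The \emph{systolic volume} $\mathfrak S(G,\alpha)$ is the infimum of their volumes. For $n\ge3$, Babenko and Balacheff proved that $\mathfrak S(G,d\alpha)=O(d/\log d)$, and that the sequence is bounded for fundamental classes of graded nilmanifolds \cite{BB15}.

\begin{maincor}
Let $n\ge3$. If $G$ is virtually solvable, or if $\alpha$ is the image of the fundamental class of a manifold as in Theorem~\ref{thm-main}, then $\mathfrak S(G,d\alpha)\le(\log d)^{1+o(1)}$.
\end{maincor}

\begin{proof}
It suffices to show that $\mathfrak S(G,\beta)\le C_n\zn\beta$. Glue the simplices of a minimal cycle along cancelling faces, subdivide barycentrically twice, and take the connected sum of the components. This gives a simplicial pseudomanifold representing $\beta$ with $O(\zn\beta)$ top simplices. Make all simplices regular of unit side. Every loop shorter than a dimensional constant then lies in the open star of a vertex, and is contractible.
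\end{proof}

\subsection*{Open problems and further questions}
Our results determine the exponent of $\log d$ in the worst case, but not the exact order of growth. The remaining loss comes from the cost of multiplying polynomials, and we do not know whether it is necessary.

\begin{mainquest}
Does Theorem~\ref{thm-main} hold with $\eps=0$? In particular, is $\zn{d[M]}=O(\log d)$ for every simply connected manifold $M$?
\end{mainquest}

\subsection*{Plan of the paper}
Section~\ref{sec-prel} sets up bounded homological algebra and introduces compressible complexes. Theorem~\ref{thm-lower} is proved in Section~\ref{sec-lower}, which is independent of the rest. Theorems~\ref{thm-main} and~\ref{thm-uniform} are proved in Section~\ref{sec-upper}.

\section{Preliminaries}\label{sec-prel}

\subsection{Based complexes and bounded maps}
Let $C$ and $C'$ be graded free abelian groups with given bases. For $c\in C\otimes\Q$, we write $\lone c$ for the $\ell^1$-norm and $\supp c$ for the set of basis elements occurring in $c$.

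\begin{defn}
A \emph{bounded map} $C\to C'$ is a graded linear map $f\colon C\otimes\Q\to C'\otimes\Q$ with the following property. For each $q$ there is a positive integer $K$ such that $Kf(\sigma)\in C'$ and $\lone{f(\sigma)}\le K$ for all basis elements $\sigma$ of degree $q$. It is \emph{integral} if $f(C)\subseteq C'$. A family of maps is \emph{uniformly bounded} if its direct sum is bounded.

A \emph{based complex} is a bounded below chain complex of free abelian groups, with given bases and bounded differential.
\end{defn}

Thus a bounded map may have denominators, but only bounded ones. Note that $|\supp f(\sigma)|\le K^2$. Sums, compositions and tensor products of bounded maps between based complexes are bounded. \emph{From now on, all chain maps and chain homotopies between based complexes are required to be bounded.} The norm $\zn{\cdot}$ on the integral homology of a based complex is defined as in the introduction.

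For a space $X$, we write $C(X)$ for the singular chain complex. For a simplicial set $Y$, we write $C(Y)$ for the normalized chain complex, based by the nondegenerate simplices. In the connected case, $\rC$ denotes the kernel of the augmentation, with basis $\{x-x_0\mid x\ne x_0\}$ in degree zero.

The homotopy equivalence between normalized and unnormalized chains is given by universal formulas, and so is the chain homotopy induced by a simplicial homotopy. Hence both are uniformly bounded.

\subsection{The Breen--Deligne resolution}

\begin{teo}[{Breen, Deligne; see \cite[Theorem 4.5]{Sch19}}]
Every abelian group $L$ has a resolution $B(L)\to L$, functorial in $L$, in which each $B_q(L)$ is a fixed finite direct sum of groups $\Z[L^k]$. Moreover, $B_0(L)=\Z[L]$, with augmentation $\aug[a]=a$.
\end{teo}

Call a functor of one or several abelian groups \emph{free} if it is a finite direct sum of functors $\Z[L_1^{k_1}\times\dots\times L_m^{k_m}]$. By the Yoneda lemma, a natural transformation out of such a summand is determined by one arbitrary element of the target, evaluated at $(\Z^{k_1},\dots,\Z^{k_m})$. This has two consequences, which hold over $\Q$ as well.
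\begin{itemize}
\item Free functors are projective. So the comparison theorem of homological algebra produces natural chain maps and natural homotopies.
\item A natural transformation from a free functor to the linearization of a set-valued functor is uniformly bounded.
\end{itemize}

Put $B=B(\Z)$. For $a\in\Z$, let $\psi_a\colon B\to B$ be the chain map induced by multiplication by $a$. It sends basis elements to basis elements.

\begin{lemma}\label{lem-BD}
\begin{enumerate}
\item There is a uniformly bounded chain map $\mu\colon B\otimes B(A)\to B(A)$, natural in the abelian group $A$, such that $\mu([1]\otimes\,\cdot\,)$ is naturally homotopic to the identity.
\item Fix integers $c_0,\dots,c_{s-1}$. For all $a_0,\dots,a_{s-1}\in\Z$, the maps $\psi_{\sum c_ja_j}$ and $\sum c_j\psi_{a_j}$ are homotopic. The homotopies can be chosen integral and uniformly bounded in the $a_j$.
\end{enumerate}
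\end{lemma}

\begin{proof}
(1) The comparison theorem gives a chain map $B(L)\otimes B(A)\to B(L\otimes A)$, natural in both variables, which induces the identity on $H_0$. Let $\mu$ be its value at $L=\Z$. Then $\mu([1]\otimes\,\cdot\,)$ induces the identity of $A$, so it is naturally homotopic to the identity.

(2) Let $p_j\colon L^s\to L$ be the projections. The natural chain maps $(\sum c_jp_j)_*$ and $\sum c_j(p_j)_*$ from $B(L^s)$ to $B(L)$ agree on $H_0$, so they are naturally homotopic. Take $L=\Z$ and precompose with the map $B(\Z)\to B(\Z^s)$ induced by $1\mapsto(a_0,\dots,a_{s-1})$.
\end{proof}

\subsection{Compressible complexes}
Let $\overline B$ be a copy of $B$ shifted down by one degree, and write $\overline b$ for the element corresponding to $b\in B$. Define a based complex
\[
I=\Z\iota\oplus\overline B,\qquad \deg\iota=0,\qquad \partial\iota=\overline{[1]},\qquad \partial\overline b=-\overline{\partial b}.
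\]
It lives in degrees $\ge-1$. It is acyclic, because $[1]$ generates $H_*(B)=\Z$. Hence so are its tensor powers. Let $\eta\colon I\to\Z$ be the chain map with $\eta(\iota)=1$ and $\eta(\overline B)=0$, and put $\eta_r=\eta^{\otimes r}\colon I^{\otimes r}\to\Z$.

Although $I$ is contractible in the usual sense, $\eta$ has no bounded null-homotopy. The following definition is a bounded version of nilpotence with respect to an Adams tower, in the sense of Bousfield \cite{Bou79}. We write $D_{\le n}$ for the subcomplex of $D$ formed by the chains of degree at most $n$.

\begin{defn}\label{def-comp}
A based complex $C$ is \emph{compressible} if for every $n$ there is $r\ge1$ such that
\[
\eta_r\otimes\id\colon (I^{\otimes r}\otimes C)_{\le n}\longrightarrow C
\]
is null-homotopic.
\end{defn}

\begin{lemma}\label{lem-closure}
Shifts and homotopy retracts of compressible complexes are compressible. If $C'\subseteq C$ is a subcomplex spanned by part of the basis, and $C'$ and $C/C'$ are compressible, then so is $C$.
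\end{lemma}

\begin{proof}
The first statement is immediate. For the second, fix $n$. Choose $r'$ for $C'$ in degrees $\le n$, and then choose $r''$ for $C/C'$ in degrees $\le n+r'$. Put $D=(I^{\otimes r''}\otimes C)_{\le n+r'}$ and $f=\eta_{r''}\otimes\id\colon D\to C$.

The composition of $f$ with the projection to $C/C'$ is null-homotopic. Lift a null-homotopy to a map $k\colon D\to C$ using the basis. Then $g=f-\partial k-k\partial$ is a chain map $D\to C'$.

Since $I^{\otimes r'}$ lives in degrees $\ge-r'$, the complex $(I^{\otimes(r'+r'')}\otimes C)_{\le n}$ is contained in $I^{\otimes r'}\otimes D$. On it,
\[
\eta_{r'+r''}\otimes\id=\eta_{r'}\otimes f\simeq(\eta_{r'}\otimes\id_{C'})\circ(\id\otimes g)\simeq0 .\qedhere
\]
\end{proof}

\section{Lower bound}\label{sec-lower}

Let $p\colon M\to W$ be as in Theorem~\ref{thm-lower}, and put $k=n-1$. The proof relies on two lemmas. The first expresses the degree of a cycle through a cochain whose coboundary is bounded.

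\begin{lemma}\label{lem-cocycle}
There are real singular cochains $\tau$, $b$, $\beta$ on $M$, of degrees $1$, $k$, $n$, with the following properties. The cochains $\delta\tau$, $b$ and $\beta$ are bounded, $b$ is a coboundary, and every cycle $z$ representing $d[M]$ satisfies
\[
\langle\tau\cup b+\beta,z\rangle=d\vol(W).
\]
\end{lemma}

\begin{proof}
Let $\omega$ be the volume form of $W$. Let $\theta$ be a connection form on $M$ with integral $1$ on the fibres, and write $d\theta=p^*\Omega$. Orient $M$ so that $\int_M\theta\wedge p^*\omega=\vol(W)$. The universal cover $\widetilde M$ is a principal $\R$-bundle over $\HH^k$, whose projection we also denote by $p$.

For $x,y\in\widetilde M$, lift the geodesic from $p(x)$ to $p(y)$ horizontally, starting at $x$. Let $\tau(x,y)\in\R$ be the displacement from the endpoint of this lift to $y$. The function $\tau$ is smooth and $\pi_1(M)$-invariant, so it defines a $1$-cochain on $M$. Up to sign, $\delta\tau(x,y,w)$ is the integral of $\Omega$ over a geodesic triangle. Therefore $|\delta\tau|\le C_0$, where $C_0=\pi\sup|\Omega|$.

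Put $t_x=\tau(x,\cdot)$. The form $\theta-dt_x$ is pulled back from $\HH^k$, and so
\begin{equation}\label{eq-primitive}
\theta\wedge p^*\omega=d(t_x\,p^*\omega)\qquad\text{for every }x\in\widetilde M.
\end{equation}

Given $x_0,\dots,x_q\in\widetilde M$, define a smooth simplex $\str(x_0,\dots,x_q)$ as follows. Its value at $(\lambda_0,\dots,\lambda_q)$ lies over the normalization of $\sum\lambda_ip(x_i)$ in the hyperboloid model. It is the unique point $y$ of that fibre with $\sum\lambda_it_{x_i}(y)=0$. This construction is equivariant and compatible with faces. Since $\widetilde M$ is contractible, it gives a chain map $\str$ on $C(M)$ inducing the identity in homology. Set
\[
b(x_0,\dots,x_k)=\int_{\str(x_0,\dots,x_k)}p^*\omega,\qquad
\gamma(x_0,\dots,x_k)=\int_{\str(x_0,\dots,x_k)}t_{x_0}\,p^*\omega .
\]
The volume of geodesic $k$-simplices in $\HH^k$ is bounded by a constant $V$, so $|b|\le V$. By Poincar\'e duality, $[\omega]$ is a multiple of $[\Omega]$ in $H^*(W;\R)$. As $p^*\Omega$ is exact, $b$ is a coboundary.

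Let $\sigma=\str(x_0,\dots,x_n)$. By \eqref{eq-primitive} and Stokes' theorem,
\[
\int_\sigma\theta\wedge p^*\omega=\delta\gamma(\sigma)+\int_{\str(x_1,\dots,x_n)}(t_{x_0}-t_{x_1})\,p^*\omega .
\]
Now $t_{x_0}(y)-t_{x_1}(y)=\tau(x_0,x_1)-\delta\tau(x_0,x_1,y)$. Hence the last integral equals $(\tau\cup b)(\sigma)+\beta(\sigma)$, where $|\beta|\le C_0V$. Summing over $\str(z)$ gives the formula.
\end{proof}

The second lemma is the determinant estimate that is commonly used to bound torsion in homology.

\begin{lemma}\label{lem-cramer}
Let $Y$ be a finite $\Delta$-complex with $E$ edges, and let $\tau$ be a real $1$-cochain on $Y$ with $|\delta\tau|\le C_0$. Then there is $\tau'$ with $\delta\tau'=\delta\tau$ and $|\tau'|\le C_0E3^E$.
\end{lemma}

\begin{proof}
The linear system $\delta\tau'=\delta\tau$ is solvable. Its matrix is integral, with rows of $\ell^1$-norm at most $3$. Choose a nonsingular square submatrix of maximal size, and set the remaining unknowns equal to zero. Its determinant has absolute value at least $1$, and its minors have absolute value at most $3^E$. Cramer's rule gives the bound.
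\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lower}]
Let $z$ be an integral cycle representing $d[M]$, and put $N=\lone z\ge1$. The simplices of $z$ and their faces form a $\Delta$-complex $Y$ with $E\le\binom{n+1}2N$ edges. Apply Lemma~\ref{lem-cramer} to the restriction of $\tau$ to $Y$.

The cochain $\tau-\tau'$ is a cocycle on $Y$ and $b$ is a coboundary, so $\langle(\tau-\tau')\cup b,z\rangle=0$. By Lemma~\ref{lem-cocycle},
\[
d\vol(W)=\langle\tau'\cup b+\beta,z\rangle\le N\big(C_0E3^E\sup|b|+\sup|\beta|\big).
\]
Thus $d\le C^N$ for a constant $C$ depending only on $M$.
\end{proof}

\section{Upper bound}\label{sec-upper}

The upper bounds follow from two propositions. The first is topological and the second is purely algebraic.

\begin{prop}\label{prop-top}
Let $(X_j)$ be any family of path-connected spaces whose fundamental groups have type $\ell$. Then $\bigoplus_j\rC(X_j)$ is compressible.
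\end{prop}

\begin{prop}\label{prop-alg}
Let $C$ be compressible, and fix $n$ and $\eps>0$. There is $K$ such that, for every cycle $z\in C_n$ and every $d\ge2$,
\[
\zn{d[z]}\le K(\log d)^{1+\eps}\lone z .
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-uniform} assuming Propositions~\ref{prop-top} and~\ref{prop-alg}]
If no constant works, choose for each $j\ge1$ a space $X_j$, a class $\alpha_j$ and an integer $d_j$ violating the inequality with $K=j$. This contradicts Proposition~\ref{prop-alg} for the compressible complex $\bigoplus_j\rC(X_j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main} assuming Propositions~\ref{prop-top} and~\ref{prop-alg}]
Let $G=\pi_1(M)$, and let $S_q$ be the set of singular $q$-simplices of $\widetilde M$. Suppose that $N_\bullet$ is a semi-simplicial $G$-set all of whose stabilizers $G_v$ have type $\ell$. Consider the double complex
\[
D_{p,q}=\Z[(N_p\times S_q)/G].
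\]
Its $p$-th column is $\bigoplus_{v\in N_p/G}C(\widetilde M/G_v)$. The total complex $D$ has two integral chain maps
\[
\pi\colon D\to C(M),\qquad \kappa\colon D\to\Z[N_\bullet/G].
\]
Here $\pi$ is the projection on the column $p=0$ and vanishes for $p>0$. Similarly, $\kappa$ is the projection on the row $q=0$ and vanishes for $q>0$.

Let $E$ be the part of $\ker\kappa$ with $p\le n$. It has a finite filtration by columns, whose quotients are shifts of the complexes $\bigoplus_v\rC(\widetilde M/G_v)$. By Proposition~\ref{prop-top} and Lemma~\ref{lem-closure}, $E$ is compressible.

It suffices to find $N_\bullet$ and an $n$-cycle $\zeta\in\ker\kappa$ with $\pi_*[\zeta]=k[M]$ for some $k\ge1$. Indeed, such a cycle lies in $E$, and
\[
\zn{d[M]}\le\zn{\lfloor d/k\rfloor[\zeta]}+k\zn{[M]},
\]
so Proposition~\ref{prop-alg} applies.

In case (1), we may assume that the cover consists of finitely many connected sets $U_1,\dots,U_m$. The images of their fundamental groups have type $\ell$ for some $\ell$. Let $N_p$ be the set of tuples $(V_0,\dots,V_p)$ with nonempty intersection, where $V_i$ is a component of the preimage of $U_{j_i}$ in $\widetilde M$ and $j_0<\dots<j_p$. All stabilizers have type $\ell$, and $N_p$ is empty for $p\ge n$.

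The pairs $((V_0,\dots,V_p),\sigma)$ with $\sigma$ contained in $V_0\cap\dots\cap V_p$ span a subcomplex of $D$. It is the Mayer--Vietoris double complex of the cover, on which $\pi$ induces an isomorphism in homology. So there is a cycle $\zeta$ with $\pi_*[\zeta]=[M]$. Since $D_{n,0}=0$, we have $\kappa(\zeta)=0$.

In case (2), let $N_p=G^{p+1}$. Then $\pi_*$ is an isomorphism, and $\kappa_*\pi_*^{-1}$ is the map $H_*(M;\Z)\to H_*(G;\Z)$ induced by the classifying map. It kills $k[M]$ for some $k\ge1$. Since $\kappa$ is surjective, the long exact sequence in homology provides $\zeta$.
\end{proof}

It remains to prove the two propositions. Section~\ref{sec-EM} treats Eilenberg--Mac~Lane complexes, and Section~\ref{sec-twisted} passes to Postnikov towers and proves Proposition~\ref{prop-top}. In Section~\ref{sec-binary} we remove large coefficients from a cycle, at a polylogarithmic cost for each basis element. In Section~\ref{sec-toom} we prepare cycles with small support and moderate coefficients. These two steps are combined in Section~\ref{sec-final}.

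\subsection{Eilenberg--Mac~Lane complexes}\label{sec-EM}
Let $K(A,k)$ be the standard minimal simplicial model of the Eilenberg--Mac~Lane space. Its set of $q$-simplices is naturally $A^{\binom qk}$.

\begin{lemma}\label{lem-EM}
Fix $k\ge1$. The chain map $\eta\otimes\id\colon I\otimes\rC(K(A,k))\to\rC(K(A,k))$ has a null-homotopy that is natural in the abelian group $A$ and uniformly bounded.
\end{lemma}

\begin{proof}
We first prove the same statement for $B(A)$. Take $\mu$ from Lemma~\ref{lem-BD}, and a natural homotopy $u$ with $\partial u+u\partial=\id-\mu([1]\otimes\,\cdot\,)$. Set
\[
h(\iota\otimes x)=u(x),\qquad h(\overline b\otimes x)=\mu(b\otimes x).
\]
Then $\partial h+h\partial=\eta\otimes\id$. Let $B(A)[k]$ denote $B(A)$ shifted up by $k$. Applying $h$ to the first tensor factor proves the statement for
\[
P(A)=\bigoplus_{i\ge1}(B(A)[k])^{\otimes i},
\]
which is a free functor in each degree.

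It now suffices to show that, over $\Q$, the complex $\rC=\rC(K(A,k))$ is a natural homotopy retract of $P(A)$. Indeed, in each degree $\rC$ is a natural summand of the free functor of unnormalized chains. So all natural maps between these complexes are uniformly bounded.

We work over $\Q$. The complex $\rC$ consists of projective functors, starts in degree $k$, and has $H_k=A\otimes\Q$. Hence there is a natural chain map $c\colon\rC\to B(A)[k]$ inducing the identity on $H_k$. Let $P_i$ be the complex of coinvariants of $(B(A)[k])^{\otimes i}$ under the symmetric group, acting with Koszul signs. Then $\bigoplus_iP_i$ is a natural summand of $P(A)$.

Compose the iterated reduced Alexander--Whitney diagonal $\rC\to\rC^{\otimes i}$ with $c^{\otimes i}$ and with the projection to $P_i$. Together, these maps give a natural chain map
\[
f\colon\rC\to\bigoplus_{i\ge1}P_i .
\]
For finitely generated $A$, the map induced by $f$ in cohomology is the cup product on graded symmetric tensors in $H^k(K(A,k);\Q)$. It is an isomorphism, because $H^*(K(A,k);\Q)$ is the free graded commutative algebra on $H^k$. By taking direct limits, $f$ is a quasi-isomorphism for all $A$. Both sides are bounded below complexes of projective functors, so $f$ is a natural homotopy equivalence.
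\end{proof}

\subsection{Twisted products and proof of Proposition~\ref{prop-top}}\label{sec-twisted}
We use the standard theory of minimal complexes and minimal fibrations, as in \cite{May67}.

\begin{lemma}\label{lem-fibration}
Fix $k\ge1$. Let $(E_j\to Y_j)$ be a family of minimal Kan fibrations with fibres $K(A_j,k)$, where each $Y_j$ has one vertex. If $\bigoplus_j\rC(Y_j)$ is compressible, then so is $\bigoplus_j\rC(E_j)$.
\end{lemma}

\begin{proof}
All bounds below depend only on $k$ and the degree, so we drop the index $j$. Put $F=K(A,k)$. A minimal fibration over a connected base is a twisted cartesian product $E=F\times_\tau Y$, where $\tau$ takes values in the simplicial automorphism group of $F$ \cite[\S\S11, 19, 20]{May67}. The vertices of this group are the automorphisms of $A$.

We recall the twisted Eilenberg--Zilber theorem \cite{Shi62,Gug72}, in order to see that it is bounded. The differential of $C(E)$ is that of $C(F\times Y)$ plus
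\[
\delta(x,y)=(\tau(y)\cdot d_0x,d_0y)-(d_0x,d_0y).
\]
The map $\delta$ lowers the filtration by skeleta of $Y$. The Alexander--Whitney map $\mathrm{AW}$, the shuffle map $\nabla$ and the Eilenberg--Mac~Lane homotopy $\Phi$ preserve this filtration, and are given by universal formulas. The perturbation lemma gives a homotopy equivalence between $C(E)$ and $C(F)\otimes C(Y)$ with the differential
\[
\partial=\partial_\otimes+\sum_{i\ge0}\pm\,\mathrm{AW}\,(\delta\Phi)^i\,\delta\,\nabla .
\]
The maps and homotopies of this equivalence are given by similar series. In degree $q$, each series has at most $q+2$ nonzero terms, so all of them are bounded.

Write $\partial=\partial_\otimes+\delta_1+\delta_2+\cdots$, where $\delta_i$ lowers the $Y$-degree by $i$ and raises the $F$-degree by $i-1$. Only the term $\mathrm{AW}\,\delta\,\nabla$ contributes to $\delta_1$, and it gives
\begin{equation}\label{eq-delta1}
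\delta_1(x\otimes y)=(-1)^{\deg x}(g_yx-x)\otimes d_0y,
\end{equation}
where $g_y\in\mathrm{Aut}(A)$ is the initial vertex of $\tau(y)$. Since $F$ has one vertex, $T=\rC(F)\otimes C(Y)$ is a subcomplex, with quotient $C(Y)$. Pass to positive degrees and apply Lemma~\ref{lem-closure}. It remains to show that $T$ is compressible.

Let $h$ be the null-homotopy of Lemma~\ref{lem-EM}, and put $H=h\otimes\id\colon I\otimes T\to T$. Define a chain map homotopic to $\eta\otimes\id$ by
\[
\varphi=\eta\otimes\id-\partial H-H\partial\colon I\otimes T\to T.
\]
The map $h$ commutes with the automorphisms of $A$. By \eqref{eq-delta1}, the contribution of $\partial_I+\partial_\otimes+\delta_1$ to $\partial H+H\partial$ is therefore exactly $\eta\otimes\id$. Only the terms $\delta_i$ with $i\ge2$ remain, so $\varphi$ lowers the $Y$-degree by at least $2$.

Put $\varphi_1=\varphi$ and $\varphi_r=\varphi\circ(\id\otimes\varphi_{r-1})\colon I^{\otimes r}\otimes T\to T$. Then $\varphi_r$ is homotopic to $\eta_r\otimes\id$, and it lowers the $Y$-degree by at least $2r$. A basis element of $I^{\otimes r}\otimes T$ of degree at most $n$ has $Y$-degree at most $n+r-1$. Hence $\varphi_r$ vanishes in degrees $\le n$ as soon as $r\ge n$.
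\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-top}]
Again we suppress the index of the family. The singular complex of $X$ deformation retracts onto a minimal Kan complex, by which we replace $X$. Let $G=\pi_1(X)$, and let $S$ be a normal solvable subgroup of derived length and index at most $\ell$.

The reduced normalized complex of the nerve of $G/S$ is contracted by
\[
[g_1|\cdots|g_q]\longmapsto\frac1{|G/S|}\sum_{g\in G/S}[g|g_1|\cdots|g_q].
\]
The denominators divide $\ell!$, so this complex is compressible.

Let $S^{(i)}$ be the derived series of $S$. The nerve of $G/S^{(i+1)}$ is a minimal fibration over the nerve of $G/S^{(i)}$, with fibre $K(S^{(i)}/S^{(i+1)},1)$. After $\ell$ steps we reach the nerve of $G$, which is the first Postnikov stage $P_1X$. For $k\ge2$, the stage $P_kX$ is a minimal fibration over $P_{k-1}X$ with fibre $K(\pi_k(X),k)$. By Lemma~\ref{lem-fibration}, $\rC(P_kX)$ is compressible for every $k$.

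Finally, fix $n$. The map $\rC(X)\to\rC(P_{n+1}X)$ is an isomorphism of based complexes in degrees $\le n+1$. A null-homotopy as in Definition~\ref{def-comp} for $\rC(P_{n+1}X)$ takes values in these degrees. Precomposing it with $I^{\otimes r}\otimes\rC(X)\to I^{\otimes r}\otimes\rC(P_{n+1}X)$ gives one for $\rC(X)$.
\end{proof}

\subsection{Binary expansions}\label{sec-binary}
For the rest of the paper, fix a compressible complex $C$ and a degree $n$. Choose $r$ and a null-homotopy $h$ as in Definition~\ref{def-comp}. Choose an integer $K_0\ge1$ such that $K_0h$ is integral. For every integral chain $w\in(I^{\otimes r}\otimes C)_n$ we have
\begin{equation}\label{eq-homotopy}
K_0(\eta_r\otimes\id)(w)=K_0h(\partial w)+\partial\big(K_0h(w)\big).
\end{equation}
Our task is thus to find chains $w$ with prescribed image under $\eta_r\otimes\id$ and with small boundary. The size of $w$ itself is irrelevant.

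For $x\ge0$ and for a chain $c=\sum_\sigma c_\sigma\sigma$, put
\[
f(x)=\sum_{t\ge0}(t+1)^{r-1}\min\{1,2^{-t}x\},\qquad\lambda(c)=\sum_\sigma f(|c_\sigma|).
\]
The function $f$ is concave and nondecreasing, with $f(0)=0$ and $f(x)=O(\log^r(2+x))$. Consequently,
\begin{equation}\label{eq-lambda}
\lambda(c+c')\le\lambda(c)+\lambda(c'),\qquad\lambda(c)\le|\supp c|\cdot f(\lone c).
\end{equation}

\begin{lemma}\label{lem-binary}
There is $K_1$ such that $\zn{K_0[z]}\le K_1\lambda(z)$ for every cycle $z\in C_n$.
\end{lemma}

\begin{proof}
Choose $\rho\in B_1$ with $\partial\rho=2[1]-[2]$. Define elements of $I$ by
\[
x_a=\overline{[2^a]}\quad(a\ge0),\qquad v_0=\iota,\qquad v_a=\overline{\psi_{2^{a-1}}(\rho)}\quad(a\ge1).
\]
Their norms are uniformly bounded. They satisfy $\partial v_0=x_0$ and $\partial v_a=x_a-2x_{a-1}$ for $a\ge1$.

Let $z_t$ be obtained from $2^{-t}z$ by rounding every coefficient towards zero. For $a=(a_1,\dots,a_r)\in\Z_{\ge0}^r$, write $|a|=\sum_i a_i$. Consider the finite sum
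\[
w=\sum_a v_{a_1}\otimes\dots\otimes v_{a_r}\otimes z_{|a|}.
\]
Then $(\eta_r\otimes\id)(w)=z$, and summation by parts gives
\[
\partial w=\sum_{i=1}^r\sum_a v_{a_1}\otimes\dots\otimes x_{a_i}\otimes\dots\otimes v_{a_r}\otimes(z_{|a|}-2z_{|a|+1})
+\sum_a v_{a_1}\otimes\dots\otimes v_{a_r}\otimes\partial z_{|a|}.
\]
Both $z_t-2z_{t+1}$ and $z_t-2^{-t}z$ have norm at most $\sum_\sigma\min\{1,2^{-t}|z_\sigma|\}$. Moreover, $\partial z_t=\partial(z_t-2^{-t}z)$, since $z$ is a cycle. At most $(t+1)^{r-1}$ indices $a$ satisfy $|a|=t$. Hence $\lone{\partial w}=O(\lambda(z))$, and \eqref{eq-homotopy} gives the statement.
\end{proof}

Applied to multiples of a cycle, this lemma already yields Proposition~\ref{prop-alg} with exponent $r$ in place of $1+\eps$.

\subsection{Interpolation}\label{sec-toom}
The next lemma produces chains whose boundaries have almost linear support. The price is that their coefficients are no longer bounded.

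\begin{lemma}\label{lem-toom}
Fix $r\ge1$ and $\eps>0$. There is $c>0$ with the following property. For every $m\ge2$ there are an integer $D$, with $1\le D\le m^c$, and chains $w_0,\dots,w_{m-1}\in(I^{\otimes r})_0$ such that
\[
\eta_r(w_j)=2^jD,\qquad\lone{\partial w_j}\le m^c,\qquad\Big|\bigcup_{j<m}\supp\partial w_j\Big|\le c\,m^{1+\eps}.
\]
\end{lemma}

\begin{proof}
Choose an integer $s\ge2$ with $rs+1\le s^{1+\eps/2}$. Up to enlarging $c$, we may assume that $m=s^k$. All constants in this proof may depend on $r$ and $s$, but not on $k$.

\smallskip
\emph{Step 1: generating functions.}
For $m\ge1$, let $J_m$ be the graded $\Z[t]$-module $I\otimes\Z[t]$ with the differential
\[
\partial\iota=\overline{[1]}-t^m\,\overline{[2^m]},\qquad\partial\overline b=-\overline{\partial b}.
\]
Modulo $t^m$, this is the differential of $I$. Tensor powers of $J_m$ are taken over $\Z[t]$.

For $S\subseteq\{1,\dots,r\}$, let $J^S$ be the summand of $J_m^{\otimes r}$ with $\overline B$ in the factors belonging to $S$, and $\iota$ in the others. Write $y_S$ for the component in $J^S$ of a chain $y$. The differential splits as $\partial=\partial'+\partial''_m$. The part $\partial'$ comes from $B$, preserves each $J^S$, and does not depend on $m$. The part $\partial_m''$ comes from $\partial\iota$ and adds one element to $S$.

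The norm of a chain will be the sum of the norms of its coefficients with respect to $t$. Its support will be the union of their supports, a set of basis elements of $I^{\otimes r}$.

If $y$ has degree $-1$, then $y_\varnothing=0$, and $y_{\{1\}}=\overline b\otimes\iota\otimes\dots\otimes\iota$ for some $b\in B_0[t]$. Put $\nu(y)=\aug(b)\in\Z[t]$. Let $D_0=(rs)!$. We shall construct cycles $y^{(k)}$ of degree $-1$ in $J_{s^k}^{\otimes r}$ with
\begin{equation}\label{eq-nu}
\nu(y^{(k)})=D_0^k\sum_{j<s^k}(2t)^j .
\end{equation}

\smallskip
\emph{Step 2: the initial cycle.}
Let $R=\Z[t]\iota\oplus\Z[t]x$ be the complex with $\partial\iota=(1-2t)x$. The augmentation of $B$ gives a surjective quasi-isomorphism $J_1\to R$. Both are bounded below complexes of free modules, so $J_1^{\otimes r}\to R^{\otimes r}$ is also a surjective quasi-isomorphism. In particular, it is surjective on cycles. The chain
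\[
\xi=\sum_{i=1}^r\iota^{\otimes(i-1)}\otimes x\otimes\iota^{\otimes(r-i)}
\]
is a cycle, since $(1-2t)\xi=\partial(\iota^{\otimes r})$. Let $y^{(0)}$ be a cycle lifting $\xi$. Then $\nu(y^{(0)})=1$.

\smallskip
\emph{Step 3: passing from $m$ to $sm$.}
Let $m=s^k$. Consider the polynomial with operator coefficients
\[
G(T)=\sum_{a=0}^{s-1}T^a\,\psi_{2^{ma}},
\]
acting on $\overline B$. Define $\Psi\colon J_m\to J_{sm}$ to fix $\iota$ and to act as $G(t^m)$ on $\overline B$. It is a chain map, because the following sum telescopes:
\[
G(t^m)\big(\overline{[1]}-t^m\,\overline{[2^m]}\big)=\overline{[1]}-t^{sm}\,\overline{[2^{sm}]}.
\]
On $J^S$, the map $\Psi^{\otimes r}$ acts as $G(t^m)^{\otimes S}$. This may multiply the size of the support by $s^{|S|}$, so we replace it by a cheaper homotopic map.

The polynomial $G(T)^{\otimes S}$ has degree at most $rs$ in $T$. Let $\Lambda_0,\dots,\Lambda_{rs}$ be $D_0$ times the Lagrange polynomials for the nodes $0,\dots,rs$. They lie in $\Z[T]$, and
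\[
D_0\,G(T)^{\otimes S}=\sum_{i=0}^{rs}\Lambda_i(T)\,G(i)^{\otimes S}.
\]
Put $e_i=\sum_{a<s}i^a2^{ma}$. By Lemma~\ref{lem-BD}(2), $G(i)$ is homotopic to $\psi_{e_i}$, through integral homotopies bounded independently of $m$. The same is then true of their tensor powers. Let $F$ act on $J^S$ as
\[
F=\sum_{i=0}^{rs}\Lambda_i(t^m)\,\psi_{e_i}^{\otimes S}.
\]
We obtain a $\Z[t]$-linear map $\Theta$ of degree one, preserving each $J^S$, with
\[
F=D_0\Psi^{\otimes r}+\partial'\Theta+\Theta\partial' .
\]
In the degrees $-1$ and $-2$, the map $\Theta$ sends each basis element to a chain whose norm is bounded independently of $m$.

For $y=y^{(k)}$, define the cycle
\[
y^{(k+1)}=D_0\Psi^{\otimes r}y+\partial\Theta y\in J_{sm}^{\otimes r}.
\]
Since $\partial'y=-\partial''_my$, we have
\begin{equation}\label{eq-recursion}
y^{(k+1)}=Fy+\big(\partial''_{sm}\Theta+\Theta\,\partial''_m\big)y .
\end{equation}
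As $y_\varnothing=0$, the second summand has no component in $J^{\{1\}}$. Hence
\[
\nu(y^{(k+1)})=\sum_i\Lambda_i(t^m)\,e_i\,\nu(y)=D_0\sum_{a<s}(2t)^{ma}\,\nu(y),
\]
which proves \eqref{eq-nu} by induction.

\smallskip
\emph{Step 4: estimates.}
By \eqref{eq-recursion}, each step multiplies the norm by at most a constant. So $\lone{y^{(k)}}$ is bounded by a fixed power of $m=s^k$, and so is $D=D_0^k$.

Let $N_q(k)$ be the total size of the supports of the components $y^{(k)}_S$ with $|S|=q$. Each $\psi_{e_i}^{\otimes S}$ sends basis elements to basis elements. The second summand of \eqref{eq-recursion} increases $|S|$ by one. Therefore, for a constant $C_1$,
\[
N_q(k+1)\le(rs+1)N_q(k)+C_1N_{q-1}(k),\qquad N_0(k)=0 .
\]
Thus $\sum_qN_q(k)u^q$ is bounded coefficientwise by $(rs+1+C_1u)^k\sum_qN_q(0)u^q$. Only the powers $u^q$ with $q\le r$ occur, so
\[
|\supp y^{(k)}|=O\big((k+1)^r(rs+1)^k\big)=O(m^{1+\eps}).
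\]

\smallskip
\emph{Step 5: conclusion.}
For $j<m$, let $y_j$ be the coefficient of $t^j$ in $y^{(k)}$. Since the differentials of $J_m$ and $I$ agree modulo $t^m$, the chain $y_j$ is a cycle of $I^{\otimes r}$. This complex is acyclic, so $y_j=\partial w_j$ for an integral chain $w_j$.

The component of $\partial w_j$ with $S=\{1\}$ is $\eta_r(w_j)\,\overline{[1]}\otimes\iota^{\otimes(r-1)}$ plus a $\partial'$-boundary. Applying the augmentation and \eqref{eq-nu}, we get $\eta_r(w_j)=2^jD$. The other two conditions were checked in Step 4.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-alg}}\label{sec-final}
We first use Lemma~\ref{lem-toom} to represent a multiple close to $d[z]$ by a cycle with small support. We then use Lemma~\ref{lem-binary} to remove its coefficients and to handle the remainder.

\begin{proof}
Let $z\in C_n$ be a cycle and $d\ge2$, and put $m=\lceil\log_2d\rceil+1$. Implicit constants below do not depend on $z$ or $d$. Take $D$ and $w_0,\dots,w_{m-1}$ from Lemma~\ref{lem-toom}, and write
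\[
d=K_0^2Dq+e,\qquad 0\le e<K_0^2D,\qquad q=\sum_{j<m}q_j2^j,\quad q_j\in\{0,1\}.
\]
Let $w=\sum_jq_jw_j$ and $y=\partial w$. Then
\[
\eta_r(w)=Dq,\qquad|\supp y|\le c\,m^{1+\eps},\qquad\lone y\le m^{c+1}.
\]
By \eqref{eq-homotopy} applied to $w\otimes z$, the chain $z'=K_0h(y\otimes z)$ is an integral cycle representing $K_0Dq[z]$.

The cycle $z'$ is a sum of $\lone z$ chains $\pm K_0h(y\otimes\sigma)$, where $\sigma$ is a basis element of $C_n$. Each of them has support of size $O(m^{1+\eps})$ and norm $O(m^{c+1})$. By Lemma~\ref{lem-binary} and \eqref{eq-lambda},
\[
\zn{K_0^2Dq[z]}\le K_1\lambda(z')=O\big(m^{1+\eps}(\log m)^r\lone z\big).
\]

For the remainder, write $e=K_0e'+e''$ with $0\le e''<K_0$. Then $e'\le K_0m^c$, and the same two estimates give
\[
\zn{e[z]}\le K_1f(e')\lone z+K_0\lone z=O\big((\log m)^r\lone z\big).
\]
Altogether, $\zn{d[z]}=O\big((\log d)^{1+2\eps}\lone z\big)$. Since $\eps$ is arbitrary, this proves the proposition, and with it Theorems~\ref{thm-main} and~\ref{thm-uniform}.
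\end{proof}

\end{document}
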